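\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\Map}{Map}
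\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Colin}{Colin}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Graphs and the Orthogonal Derivatives of $B\Top(V)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine every derivative of the functor $V\mapsto B\Top(V)$ beyond the first, integrally and with its group action. For $n\geqslant 2$ the $n^{th}$ derivative is, up to a suspension, the Spanier--Whitehead dual of the compactified moduli space of metric graphs of rank $n$ with a basis of their first homology. Thus the layers of the tower are described by Outer space. As an application, we identify their rational homotopy groups with the homology of Kontsevich's graph complex.
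\end{abstract}

\section{Introduction}

Orthogonal calculus attaches to a functor of inner product spaces a sequence of spectra. The $n^{th}$ of these has an action of $O(n)$ and determines the $n^{th}$ layer in a tower of polynomial approximations. Two examples have guided the subject since the work of Weiss \cite{W95}, and they head the list in the model categorical account of Barnes and Oman \cite{BO}. One is $BO(V)$, whose derivatives were found by Arone \cite{A02}. The other is $B\Top(V)$, the classifying space of the homeomorphism group of $V$. Its derivatives measure how homeomorphisms of Euclidean space, and hence diffeomorphisms of discs, vary with the dimension. The first is Waldhausen's $A(\ast)$. Krannich and Randal-Williams found the rational homotopy type of the second \cite{KRW}. In this paper we find all the derivatives after the first.

Fix $n\geqslant2$. A \textbf{metric graph of rank $n$} is a finite connected graph $\Gamma$ with first Betti number $n$, all of whose vertices have valence at least three, with a positive length $\ell_e$ on each edge. The form $\sum\ell_ex_e^2$ is an inner product on $H_1(\Gamma;\R)$. Let $\cX_n$ be the space of such graphs together with an orthonormal basis of $H_1(\Gamma;\R)$. It is topologised as usual, so that shrinking a forest to length zero collapses it. Equivalently, $\cX_n$ is the frame bundle of the homology representation over the quotient of unprojectivised Outer space \cite{CV} by $\mathrm{Out}(F_n)$. Write $\cX_n^+$ for its one-point compactification, $D$ for the Spanier--Whitehead dual and $\ad_n$ for the adjoint representation of $O(n)$. Our main result, theorem \ref{thm:main}, is an equivalence of spectra with $O(n)$--action
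\[
\partial_nB\Top\;\simeq\;S^{1+\ad_n}\wedge D(\cX_n^+).
\]

Graphs have long been expected here, at least rationally. Kontsevich used them to define characteristic classes of disc bundles \cite{Kon}, and Watanabe showed that some of these are non-zero \cite{Wat}. Graph homology also computes the automorphisms of the rationalised little discs operads \cite{Wil,FTW}. The survey \cite{RW} describes the resulting conjectural picture. In the integral setting, Arone described the derivatives of suspension spectra of embedding spaces by forests, and announced a description of the unstable derivatives by connected graphs \cite{A09}. There the source of the embeddings is fixed. The difficulty for $B\Top(V)$ is that the source grows with $V$ and the codimension is zero.

We deal with the codimension by adding a second variable. Let $F(V,W)$ be the space of bounded embeddings of $V$ in $V\oplus W$, modulo immersions. Then $F(V,0)$ is a model for $\Omega\Top(V)$, while $F(V,\HH)$ is within reach of embedding calculus. The unit quaternions act freely on the complement of $V$ in $V\oplus\HH$. We deduce that the higher $V$--derivatives of $F(V,0)$ and $F(V,\HH)$ agree once the Euler class of $\HH$ is inverted. It then suffices to find the whole $W$--tower of the $V$--derivatives and to evaluate it at $W=0$. We describe this tower by linear algebra, and then by spaces of graphs.

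Several ideas are borrowed. The use of $F$ as an orthogonal functor follows \cite{WW,ME}. That embedding calculus should lose little information in codimension zero is suggested by \cite{KK}. We linearise with spheres, as is done for topological Andr\'e--Quillen homology in \cite{BM}. The resolution in section \ref{sec:linear} is related to that of \cite{A09} and to the Koszul self-duality of the little discs \cite{CS}. Lemma \ref{lem:stem} is a topological form of an argument of Kontsevich and of Lambrechts and Voli\'c \cite{LV}, and the map in proposition \ref{prop:closed} is modelled on Willwacher's passage from graphs with hairs to closed graphs \cite{Wil}.

\subsubsection*{Organisation}
Section \ref{sec:calc} contains what we need about the calculus and about group actions. In section \ref{sec:bounded} we compare codimension zero with codimension four. Section \ref{sec:linear} constructs a linear model for $F$, and section \ref{sec:embcalc} relates it to embedding calculus. We rewrite the model in terms of coloured graphs in section \ref{sec:graphs} and compute it in section \ref{sec:compute}. The main theorem is proved in section \ref{sec:main}, and section \ref{sec:apps} gives its first consequences. We make no claim about the convergence of the tower of $B\Top(V)$.

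\section{Calculus and group actions}\label{sec:calc}

We collect some standard facts and prove two lemmas. The first recovers the derivatives of a functor to spaces from stable information. The second detects the trivial spectrum.

All limits and colimits are homotopy limits and colimits. Spectra with a group action are considered up to underlying equivalence, as in \cite[Section 8]{BO}. For a continuous functor $E$ from inner product spaces to based spaces or spectra, we write $T_nE$ for its $n$--polynomial approximation and $\partial_nE$ for its $n^{th}$ derivative. We use the following facts from \cite{W95,W98}; see also \cite{BO}.
\begin{itemize}
\item[(C1)] $T_n$ and $\partial_n$ commute with finite limits and filtered colimits, and with all colimits of functors to spectra. Also $\partial_n\Omega^\infty E\simeq\partial_nE$. On $n$--polynomial functors to spectra, $\partial_n$ commutes with all limits.
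\item[(C2)] Let $E^{(n)}(V)$ be the fibre of $E(V)\to\lim_{0\neq U\subset\R^n}E(V\oplus U)$. Then $\pi_i\partial_nE=\colim_V\pi_{i+n\dim V}E^{(n)}(V)$. So for $n\geqslant2$, the spectrum $\partial_nE$ depends only on the homotopy groups of $E(V)$ above degree $\dim V+c$, for any constant $c$.
\item[(C3)] A map that is $((n+1)\dim V-c)$--connected for all $V$ is a $T_n$--equivalence.
\item[(C4)] $\partial_nE(U\oplus-)\simeq S^{nU}\wedge\partial_nE$, and $E\to E(U\oplus-)$ induces the Euler class $e_U^n\colon S^0\to S^{nU}$.
\item[(C5)] If $E(V)=(\Theta\wedge S^{gV})_{hO(g)}$, then $E^{(n)}(V)$ is $(\Theta\wedge S^{gV})_{hO(g-n)}$ for $g\geqslant n$, and is trivial for $g<n$.
\end{itemize}
For an $n$--dimensional vector space $N$ with space of frames $\Fr(N)$, the functor $\Sigma^\infty S^{\Hom(N,V)}$ is homogeneous, with derivative $\Sigma^\infty\Fr(N)_+\simeq S^{\ad_n}\wedge D\Fr(N)_+$. An $O(n)$--spectrum is \textbf{finite free} if it lies in the thick subcategory generated by $O(n)_+$. For such a spectrum, and for its smash product with any other, homotopy fixed points agree with homotopy orbits twisted by $S^{\ad_n}$.

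\begin{definition}
For a reduced homotopy functor $Z$ on finite based complexes, put $\Lin Z=\colim_k\Sigma^{-k}\Sigma^\infty Z(S^k)$. For a reduced contravariant functor $\Psi$ to spectra, put $\Colin\Psi=\lim_k\Sigma^k\Psi(S^k)$.
\end{definition}

Thus $\Colin DZ=D\Lin Z$ and $\Colin\Map_*(-,\Theta)=\Theta$.

\begin{lemma}\label{lem:colin}
Let $E$ be a functor to based spaces such that $E(W)$ is $(\dim W-c)$--connected, and let $K$ be a finite based simplicial set.
\begin{enumerate}
\item[(i)] $T_a\Sigma^\infty\Map_*(K,E)$ is the totalisation of $T_a\Sigma^\infty\Map_*(K_\bullet,E)$. The totalisation is attained at a finite stage that depends only on $a$ and $\dim K$.
\item[(ii)] The Hurewicz map $\Map_*(K,\partial_aE)\to\partial_a\Sigma^\infty\Map_*(K,E)$ is an equivalence on $\Colin$. More precisely, its fibre has a finite natural filtration such that, for each quotient, the maps in the tower defining $\Colin$ are naturally null.
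\end{enumerate}
\end{lemma}
\begin{proof}
Arone's tower for $\Sigma^\infty\Map_*(K,E)$ has layers $\Map_*(K^{(i)},\Sigma^\infty E^{\wedge i})^{h\Sigma_i}$, where $K^{(i)}$ is $K^{\wedge i}$ modulo the fat diagonal \cite{A99,AK}. The map to its $a^{th}$ stage is $((a+1)\dim W-c')$--connected, so it is a $T_a$--equivalence. Part (i) follows because $K^{(i)}=|K_\bullet^{(i)}|$ has dimension at most $i\dim K$.

For (ii), put $Y=\Map_*(K,E)$. We apply (C3) to the Goodwillie tower of the identity \cite{G03,Joh}. It shows that the fibre is a finite extension of the spectra $\partial_a(A_r\wedge(\Sigma^\infty Y)^{\wedge r})_{h\Sigma_r}$, for $2\leqslant r\leqslant a$ and certain finite spectra $A_r$.

Here we may replace $\Sigma^\infty Y$ by $T_a\Sigma^\infty Y$. Indeed, the $T_a$--trivial functors are generated under colimits by the Thom spaces $\mathrm{mor}_{a+1}(W_0,-)$ of \cite[Section 3]{BO}. By (C3) these remain $T_a$--trivial when smashed with a representable functor. Filtering by layers now gives terms
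\[
O(a)_+\wedge_{hQ}\bigl(A_r\wedge\partial_{a_1}\Sigma^\infty Y\wedge\dots\wedge\partial_{a_r}\Sigma^\infty Y\bigr),\qquad a_i\geqslant1,\quad\textstyle\sum a_i=a,
\]
where $Q$ is a closed subgroup of $O(a)$. Since $O(a)$ is a finite free $Q$--complex, such a term is built from finitely many functors $\Psi(K,\dots,K)$, with $\Psi$ reduced in each of its $r$ variables. For these, the maps in the tower factor through the diagonal $S^1\to S^r$, which is null.
\end{proof}

Let $G=S^3$ act on the quaternions $\HH$ by left multiplication, and let $e=e_\HH$. Let $\cQ$ be the triangulated category of $G$--spectra with $e$ inverted. Its morphisms are $\colim_j[X,S^{j\HH}\wedge Y]$. We call a $G$--spectrum \textbf{nilpotent} if it is zero in $\cQ$. A map is invertible in $\cQ$ exactly when its fibre is nilpotent.

\begin{lemma}\label{lem:detect}
Let $\Phi$ be a spectrum with trivial $G$--action. Let $(Y_a)$ be a tower of bounded below $G$--spectra whose connectivity tends to infinity. Suppose that the constant tower $\Phi$ is joined to $(Y_a)$ by a zig-zag of maps of towers, each of which is a pro-isomorphism or has nilpotent fibres. Then $\Phi\simeq\ast$.
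\end{lemma}
\begin{proof}
The Tate construction $X\mapsto(H\Z\wedge X)^{tG}$ inverts $e$. Hence $(H\Z\wedge\Phi)^{tG}\simeq\lim_a(H\Z\wedge Y_a)^{tG}$. This limit is trivial, since by connectivity the limits of the homotopy orbits and of the homotopy fixed points are both trivial. Every non-zero Eilenberg--Mac\,Lane summand of $H\Z\wedge\Phi$ has non-zero Tate construction, so $H\Z\wedge\Phi\simeq\ast$.

By Postnikov induction, the spectrum of maps from $\Phi$ to any bounded below spectrum is trivial. So every map $\Phi\to Y_a$ in $\cQ$ is zero. But $\Phi$ is a retract in $\cQ$ of some $Y_a$. Hence $\Phi$ is nilpotent.

Let $R$ be the endomorphism ring spectrum of $\Phi$. We have shown that $e^j=0$ in $\pi_0(S^{j\HH}\wedge R)^{hG}$ for some $j$. Restrict to $\HH P^j$ and smash with $MU$. Then $e^j$ becomes a basis element of the free $MU_*R$--module $(MU\wedge R)^*(\HH P^j)$, so $MU_*R=0$. By the nilpotence theorem \cite{DHS} the unit of $R$ is nilpotent, and so $\Phi\simeq\ast$.
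\end{proof}

\section{Bounded diffeomorphisms and embeddings}\label{sec:bounded}

We now introduce the functor of two variables that we will study, and compare its values at $W=0$ and $W=\HH$. From here on $n\geqslant2$. The symbols $\partial_n$ and $T_n$ refer to the variable $V$, while $\partial_a^W$ and $T_a^W$ refer to $W$.

\begin{definition}
Let $F(V,W)$ be the simplicial set of pairs $(f,\gamma)$ of the following kind. The map $f\colon V\to V\oplus W$ is a smooth embedding at bounded distance from the inclusion, and $\gamma$ is a path of bundle monomorphisms from $df$ to the derivative of the inclusion.

For a manifold $Y$, let $\cD(Y)(V)$ be the simplicial group of those diffeomorphisms of $Y\times V$ that move the $V$--coordinate by a bounded amount and are supported in $A\times V$ for some compact $A\subset Y$. They are allowed to move $\partial Y\times V$.
\end{definition}

Both are functors of $V$, by taking products with an identity map. We need three standard results about them.

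Firstly, conjugation by translations defines scanning maps
\[
\cD(Y\times U)(V)\to\Omega^U\cD(Y)(U\oplus V),\qquad F_c(V,W)\to\Omega^VF(V,W),
\]
where $F_c\subset F$ is the compactly supported part. They are isomorphisms on homotopy groups of positive degree; for the second we assume $\dim W\geqslant3$. See \cite[Section 1]{WW} and \cite{ME}.

Secondly, the concordances $\cD(Y\times[0,\infty))(V)$ form the fibre of $\cD(Y)(V)\to\cD(Y)(\R\oplus V)$, again in positive degrees \cite[Section 1]{WW}. This is natural in $Y$ and $V$.

Thirdly, the path $(f(tx)-f(0))/t$, for $0\leqslant t\leqslant\infty$, combines with $\gamma$ to give a natural map $F(V,0)\to\Omega\Top(V)$. After scanning, this is Morlet's equivalence between the framed diffeomorphisms of a disc and $\Omega^{V+1}\Top(V)$, valid for $\dim V\geqslant5$ \cite{BL}. So (C2) gives
\begin{equation}\label{eq:morlet}
\partial_nB\Top\simeq\Sigma^2\partial_nF(-,0).
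\end{equation}

\begin{lemma}\label{lem:shear}
Let $G$ act on itself by left translation. Then $\partial_n\cD(G)$ is nilpotent.
\end{lemma}
\begin{proof}
Put $\mathcal{C}_U=\cD(G\times U\times[0,\infty))$ and $X=\partial_n\mathcal{C}_0$. By scanning and (C4), $\partial_n\mathcal{C}_U\simeq S^{(n-1)U}\wedge X$, and the inclusion $\mathcal{C}_U(V)\subset\mathcal{C}_0(U\oplus V)$ induces $e_U$. The spectrum $X$ is the fibre of the map $e_\R^n$ on $\partial_n\cD(G)$. This map is null, so $\partial_n\cD(G)$ is a retract of $X$. It is therefore enough to show that $X$ is nilpotent.

We may assume that each $h\in\mathcal{C}_0(V)$ is a product near the boundary. Write $h(y,r,v)=(y',r',v')$, and define the usual stabilisation by
\[
(\sigma h)(y,r\theta,v)=(y',r'\theta,v'),
\]
where $\theta$ lies in the unit hemisphere of $U\times[0,\infty)$. The map $\sigma\colon\mathcal{C}_0\to\mathcal{C}_U$ is natural and $G\times O(U)$--equivariant. Replace the centre of the polar coordinates by a disc of radius $\tau$ in $U$, with its corner rounded, and let $\tau\to\infty$. This is an equivariant homotopy from $\sigma h$ to $h\times\mathrm{id}_U$ in $\mathcal{C}_0(U\oplus V)$. So on derivatives
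\begin{equation}\label{eq:sigma}
e_U\,\sigma=e_U^n.
\end{equation}

Take $U=\HH$. Let $\sigma_1$ denote $\sigma$ with $G$ acting on both $G$ and $U$, and let $\sigma_0$ denote $\sigma$ with $G$ acting trivially on $U$. By \eqref{eq:sigma}, $\sigma_1$ is invertible in $\cQ$.

The shear $\psi(y,u)=(y,yu)$ carries the second action on $G\times U$ to the first. Let $y'_\tau$ be the $G$--coordinate of $h(y,\sqrt{r^2+\tau^2},v)$, and consider the diffeomorphisms
\[
(y,r\theta,v)\longmapsto\bigl(y',\,r'\,(y'_\tau y^{-1})\theta,\,v'\bigr),\qquad0\leqslant\tau\leqslant\infty.
\]
They form a natural $G$--equivariant homotopy from $\psi(\sigma h)\psi^{-1}$ to $\sigma h$. Hence $\sigma_0$ is also invertible in $\cQ$.

Now let a second copy $G'$ of $S^3$ act on $U$ alone. By \eqref{eq:sigma}, the map $\sigma-e_U^{n-1}$ lifts $G\times G'$--equivariantly to $S(U)_+\wedge S^{(n-1)U}\wedge X$. The first two factors form a single free $G'$--cell, whose homotopy fixed points are $S^{4(n-1)+3}$. So when we forget the action of $G'$, the map $\sigma-e_U^{n-1}$ becomes a multiple of an element of $\pi_3^s$. Since $n\geqslant2$, the map $e_U^{n-1}$ becomes null. Thus $\sigma_0$ is a multiple of an element of $\pi_3^s$, and $\sigma_0^4=0$ because $\pi^s_{12}=0$. As $\sigma_0$ is invertible in $\cQ$, we conclude that $X$ is nilpotent.
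\end{proof}

\begin{proposition}\label{prop:tate}
The map $\partial_nF(-,0)\to\partial_nF(-,\HH)$ has nilpotent fibre.
\end{proposition}
\begin{proof}
We treat the embeddings and the monomorphisms separately. For the latter, the map is $O(V)\to O(V\oplus\HH)\to O(V\oplus\HH)/O(\HH)$. The first arrow induces $e^n$ and the second has constant fibre.

For the embeddings, consider the maps
\[
\cD(\ast)(V)\longrightarrow\cD(\ast)(\HH\oplus V)\longleftarrow\cD(\HH)(V).
\]
They induce $e^n$ and $e$, and all three terms map compatibly to the space of bounded embeddings of $V$ in $V\oplus\HH$. So it suffices to show that the map out of $\cD(\HH)$ has nilpotent fibre on $\partial_n$.

We may equip the embeddings with normal framings, as this changes the functor by a constant fibre $O(\HH)$. The fibre then receives a map from $\cD(\HH\smallsetminus0)$. By scanning, the isotopy extension theorem and (C2), this map is an equivalence on $\partial_n$. Finally, $\partial_n\cD(\HH\smallsetminus0)=\partial_n\cD(G\times\R)\simeq\Sigma^{n-1}\partial_n\cD(G)$, which is nilpotent by lemma \ref{lem:shear}.
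\end{proof}

\section{A linear model}\label{sec:linear}

Our next task is to approximate $F$ by taking germs of embeddings at finite sets of points. We will see that, stably, the result is a finite limit of spheres.

Sheaves take values in spaces or spectra and are hypercomplete, so that equivalences are detected on stalks. We write $\Sec$ for derived sections and $\Sec_c$ for those with compact support. Constructions such as $\Sigma^\infty$, $\Map_*(K,-)$ and $T_a^W$ are applied to a sheaf objectwise and then sheafified, so they commute with stalks. Everything below can be done in smooth families of vector spaces, and this is how it is made continuous in $V$.

Let $\Ran(V)$ be the set of finite subsets of $V$. We give it the topology with basic open sets $\{x\mid x\subset O\}$, for $O$ open in $V$. Fix $\rho>0$, and let $B$ be the open ball of radius $\rho$ in $V\oplus W$. Let $\cG$ be the sheaf on $\Ran(V)$ of germs of pairs $(f,\gamma)$ with $f(y)-y\in B$. The germs that are locally translations, with $\gamma$ constant, form a subsheaf with stalks
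\[
X(x)=\{v\colon x\to B\mid y\mapsto y+v(y)\text{ is injective}\}.
\]
Its inclusion is an equivalence, and $X(x)$ is $(\dim W-2)$--connected.

For a non-empty finite set $S$, pull $\cG$ back to $V^S$ and put
\[
L_{S,a}(K)=\Sec\bigl(V^S;T_a^W\Sigma^\infty\Map_*(K,\cG)\bigr).
\]
This is a functor of $V$ and $W$, polynomial of degree at most $a$ in $W$. It is covariant for surjections of $S$. From now on, limits and colimits over $S$ are taken over the category of non-empty finite sets and surjections. Taking germs gives a natural map
\begin{equation}\label{eq:germs}
\Map_*(K,T_a^WF)\longrightarrow\Omega^\infty\lim_SL_{S,a}(K).
\end{equation}
Strictly, we should take the colimit of $L_{S,a}$ over $\rho$ here. Proposition \ref{prop:linear} shows that this changes nothing, so we suppress it.

By lemma \ref{lem:colin}(i), $L_{S,a}$ is determined by its values on finite based sets $T$. We call the elements of $T$ \textbf{colours}. Partitions are ordered so that coarser ones are larger.

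\begin{definition}
Let $\cP=\cP(S,T)$ be the set of tuples $p=(\nu,(\lambda_c)_{c\in T})$ of partitions of $S$ with $\lambda_c\geqslant\nu$. We order it by declaring that the following moves decrease $p$.
\begin{enumerate}
\item[(a)] Refine some $\lambda_c$.
\item[(b)] Merge two blocks of $\nu$ that lie in one block of some $\lambda_c$, and join every $\lambda_{c'}$ with the resulting partition.
\end{enumerate}
Let $H_c\subset\R^{S/\nu}$ be spanned by the differences of elements lying in one block of $\lambda_c$. Put
\[
H_p=\bigoplus_{c\neq\ast}H_c,\qquad N_p=\ker\bigl(H_p\to\R^{S/\nu}/H_\ast\bigr).
\]
Let $E_\nu$ be the vector space of functions $v\colon S/\nu\times T\to V\oplus W$ that vanish on the base colour. Let $Z_p$ be the subspace of those $v$ for which there is an $x\in V^S$ such that, for every $c$, the function $x+v_c$ is constant on the blocks of $\lambda_c$. Define $M_p=\Sigma^\infty E_\nu/(E_\nu\smallsetminus Z_p)$.
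\end{definition}

If $p'\leqslant p$ then $E_{\nu'}\subset E_\nu$ and $Z_p\cap E_{\nu'}\subset Z_{p'}$. So $M$ is a functor on $\cP$. Pairing with $H_p$ identifies $E_\nu/Z_p$, and gives
\begin{equation}\label{eq:sphere}
M_p\simeq\Sigma^\infty S^{\Hom(N_p,V)\oplus\Hom(H_p,W)}.
\end{equation}
The construction is natural for surjections of $S$, by pulling back partitions. It is natural for based maps of $T$, by taking joins.

\begin{lemma}\label{lem:down}
Let $Y$ be a compact space with a finite cell decomposition. Let $\tau\colon Y\to\cP$ be constant on cells, and suppose that each $Y_{\leqslant p}=\{y\mid\tau(y)\leqslant p\}$ is closed. For $p=(\nu,\lambda)$ let $Y(p)$ be the locus where $\tau=(\nu,\lambda')$ with all $\lambda'_c\leqslant\lambda_c$. Suppose that $H_c^*(Y(p))$ is the cohomology of a point if all $\lambda_c=\nu$, and is zero otherwise. Then $\lim_\cP\mathcal{F}\simeq\Sec(Y;\tau^*\mathcal{F})$ for every functor $\mathcal{F}$ from $\cP$ to spectra.
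\end{lemma}
\begin{proof}
The space $Y_{\leqslant p}$ is filtered by the strata $Y(\nu',\lambda\vee\nu')$, where $\nu'$ runs over the partitions reachable from $\nu$ by move (b). All of these refine $\bigvee_c\lambda_c$, which is itself reachable and is the only one to contribute. So $Y_{\leqslant p}$ is acyclic. This proves the claim for functors that are constant on $\cP_{\leqslant p}$ and trivial elsewhere. Every functor is a finite limit of such functors.
\end{proof}

\begin{proposition}\label{prop:linear}
There is an equivalence
\[
\Sec\bigl(V^S;T_a^W\Sigma^\infty_+\Map_*(T,\cG)\bigr)\simeq\lim_{\cP(S,T)}T_a^WM,
\]
natural in $S$, $T$, $V$, $W$ and $a$.
\end{proposition}
\begin{proof}
An \emph{edge} is a two-element subset $\{s,s'\}$ of $S$ with a colour $c\in T$. Consider the cube $Q=[0,\infty]^{\text{edges}}$. Its open faces correspond to pairs $J\subset I$, where $I$ is the set of edges of positive weight and $J$ is the set of those of infinite weight. The type $\tau(I,J)\in\cP$ has $\nu$ generated by $J$, and $\lambda_c$ generated by $J$ and the edges of $I$ of colour $c$.

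\emph{Step 1: a resolution.} Let $x\in V^S$. Say that an edge is \emph{collapsed} if $x_s=x_{s'}$. For $v\colon S\times T\to B$ vanishing on the base colour, say that an edge is \emph{hit} if $x_s+v_{s,c}=x_{s'}+v_{s',c}$. Let $Z_I(x)$ be the set of $v$ that hit every edge of $I$. Let $E_J(x)$ be the set of $v$ such that
\begin{itemize}
\item $v_s=v_{s'}$, in all colours, for each collapsed edge of $J$, and
\item no other edge of $J$ is hit.
\end{itemize}
The conditions $v\in E_J(x)$ and $v\notin Z_I(x)$ persist when $x$ is perturbed. So locally constant sections $v$ define a sheaf $\cT_{I,J}$ on $V^S$ with stalks $\Sigma^\infty E_J(x)/(E_J(x)\smallsetminus Z_I(x))$. This stalk is trivial unless every edge of $J$ is collapsed. Inclusions make $\cT$ a functor on the faces of $Q$, and the inclusion $\Map_*(T,X(x))\subset E_J(x)$ gives a map
\[
\Sigma^\infty_+\Map_*(T,\cG)\longrightarrow\lim_{I,J}\cT_{I,J}.
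\]

We check on stalks that this is an equivalence. The limit can be taken one edge at a time, over the diagram $(\text{zero}\to\text{finite}\leftarrow\text{infinite})$. A collapsed edge of base colour is always hit. So its first arrow is an equivalence, and the limit is its value at infinity. Once all such edges are in $J$, the functor is constant in the other collapsed edges. For an edge that is not collapsed the value at infinity is trivial, so the limit is a fibre. What remains is the total fibre of the cube
\begin{equation}\label{eq:MV}
I\longmapsto\Sigma^\infty E/(E\smallsetminus Z_I(x)).
\end{equation}
Here $E$ is the convex set of those $v$ that are constant wherever $x$ is, and $I$ runs over sets of non-collapsed edges. By Mayer--Vietoris the total fibre is $\Sigma^\infty_+\Map_*(T,X(x))$.

\emph{Step 2: sections.} Let $p=\tau(I,J)$. The sheaf $\cT_{I,J}$ is supported on the linear subspace $\Delta\subset V^S$ where the edges of $J$, and the edges of $I$ of base colour, are collapsed. On $\Delta$ the set $E_J(x)$ is a fixed bounded convex open subset of $E_\nu$. Let $\Omega$ be its image in $\Hom(H_p,V\oplus W)$. The stalk at $x$ is the local homology of $\Omega$ at the point $-\delta x$, where $\delta\colon\Delta\to\Hom(H_p,V)$ is linear with cokernel $\Hom(N_p,V)$.

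By Poincar\'e duality, the constant sections give an equivalence from $\Sigma^\infty\Omega/(\Omega\smallsetminus\operatorname{im}\delta)$ to $\Sec(V^S;\cT_{I,J})$. The former is $M_p$. The stalks and the sections are homogeneous in $W$ of the same degree $\dim H_p$, so this identification is compatible with $T_a^W$.

\emph{Step 3: the poset.} The locus $Q(p)$ is the product of a compact contractible set with one copy of $[0,\infty)$ for each edge of colour $c$ that joins different blocks of $\nu$ within a block of $\lambda_c$. So lemma \ref{lem:down} applies, and $\lim_{I,J}M_{\tau(I,J)}\simeq\lim_\cP M$.

All the maps are induced by inclusions of sets of functions $v$, so they are natural in $V$ and $W$. A based map of colours acts on $Q$ by adding weights. A surjection $S'\to S$ acts by pulling back weights and giving infinite weight to the edges inside its fibres. These maps are compatible with $\cT$ and with $\tau$.
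\end{proof}

\section{Comparison with embedding calculus}\label{sec:embcalc}

In this section $V$ is fixed. We show that no information is lost by passing to germs.

We use the convergence theorem of Goodwillie, Klein and Weiss \cite[Fact 5.1]{GW}, \cite{GK}. For embeddings rel boundary of a $q$--manifold in a $d$--manifold with $d-q\geqslant3$, the map to the $k^{th}$ stage of the embedding tower is $(k(d-2-q)-q+1)$--connected. The same then holds modulo immersions.

We also use the handle induction of \cite[Section 5]{W99}. Removing $k+1$ parallel cocores from a handle gives a cube of open sets. For a functor that takes all such cubes to cartesian cubes, the value on a handlebody is a finite limit of its values on unions of a collar and discs.

Let $\mathbb{D}\subset V$ be the closed unit disc. For an open set $O$ with $\partial\mathbb{D}\subset O\subset\mathbb{D}$, let $F_{\mathbb{D}}(O)$ be the space of pairs $(f,\gamma)$ on $O$ that are standard near $\partial\mathbb{D}$ and take values in the product of $\mathbb{D}$ with the open unit ball of $W$. Then $F_{\mathbb{D}}(\mathbb{D})\simeq F_c(V,W)$.

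\begin{lemma}\label{lem:converge}
If $\dim W\geqslant3$, then $F_c(V,W)\simeq\lim_aT_a^WF_c(V,W)$.
\end{lemma}
\begin{proof}
Call a functor of $W$ convergent if it is the limit of its tower for $\dim W\geqslant3$. Finite limits of convergent functors are convergent. Suppose that $E\simeq\lim_rE_r$ in this range, that each $E_r$ is convergent, and that $E\to E_r$ is a $T^W_a$--equivalence for $r>a$. Exchanging the two limits shows that $E$ is convergent.

Let $O$ be a union of a collar and discs. Then $F_{\mathbb{D}}(O)$ is a simply connected configuration space, and its suspension spectrum is polynomial by Mayer--Vietoris. So its Goodwillie approximations are polynomial, and by the criterion and (C3) it is convergent. By handle induction, every stage of the embedding tower of $F_{\mathbb{D}}(\mathbb{D})$ is convergent. A second application of the criterion completes the proof.
\end{proof}

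\begin{proposition}\label{prop:fixedV}
For $a\geqslant1$, the map \eqref{eq:germs} induces an equivalence
\[
\partial_a^WF(V,-)\simeq\lim_S\Colin\partial_a^WL_{S,a}.
\]
\end{proposition}
\begin{proof}
Put $\cA=\partial_a^W\cG$. By lemma \ref{lem:colin}(ii), the right hand side is $\lim_S\Sec(V^S;\cA)$. We take $\rho$ to be large. The sheaf $\cA$ has three properties.
\begin{enumerate}
\item[(1)] If $x$ and $x'$ are at least $2\rho$ apart, then $\cA_{x\cup x'}\simeq\cA_x\times\cA_{x'}$.
\item[(2)] If $|x|>2a$, then the total fibre of the cube $(\cA_{x'})_{x'\subset x}$ is trivial.
\item[(3)] $\cA$ has no sections over a ray $\{sx\mid s\geqslant s_0\}$, for $s_0>0$.
\end{enumerate}
The first holds for $X$. By lemma \ref{lem:colin}, the other two can be checked on the $a^{th}$ derivative of the cube \eqref{eq:MV}. Only those $I$ with $\dim H_p=a$ contribute. Their edges of non-base colour touch at most $2a$ points, which gives (2). Along a ray, each such term is a constant sheaf on an interval $(0,s_1)$, extended by zero. This gives (3).

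Suppose that a sheaf with these properties has trivial stalks at sets of fewer than $j$ points. Let $\cE$ be its pullback to $\Sym^jV$. The sheaf maps to $O\mapsto\Sec(\Sym^jO;\cE)$, and this map is an equivalence at sets of at most $j$ points. The fibre again has the three properties. By (2) the process stops at $j=2a$. So $\cA$ has a finite natural filtration with quotients
\[
\cA'(O)=\Sec(\Sym^jO;\cE).
\]
Here $\cE$ is translation invariant and vanishes on the fat diagonal. By (1), it also vanishes on sets of diameter at least $2\rho j$.

\emph{Step 1: $\cA(V)\simeq\lim_S\Sec(V^S;\cA)$.} It suffices to treat $\cA'$. Let $\Ran_r$ be the space of non-empty subsets of $V$ with at most $r$ points, with the Hausdorff metric. It is the colimit of the $V^S$ with $|S|\leqslant r$. The sections of $\cA'$ over $\Ran_r$ are the sections of $\cE$ over
\[
I_r=\{(x,y)\in\Ran_r\times\Sym^jV\mid y\subset x\}.
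\]
Let $h_\theta$ contract $V$ linearly to the barycentre $b$ of $y$. Consider the homotopy $x\cup h_\theta x$, followed by the homotopy $y\cup h_\theta x\cup\{b\}$. Together they deform $I_r\to I_{2r+j+1}$, over $\Sym^jV$, to the section $y\mapsto y\cup\{b\}$. So the limit over $r$ is $\Sec(\Sym^jV;\cE)$.

\emph{Step 2: compact supports.} Let $\cA_c$ be the colimit, over compact $A\subset V$, of the fibre of $\cA(V)\to\cA(V\smallsetminus A)$. For $\cA'$ this is $\Sec_c(\Sym^jV;\cE)$. The support of $\cE$ is compact modulo translation, so scanning gives an equivalence $\cA_c\simeq\Omega^V\cA(V)$.

Let $\cA^{\mathbb{D}}$ be the sheaf associated with $\partial_a^WF_{\mathbb{D}}$, extended by the standard germ outside $\mathbb{D}$. Its stalk at $x$ is that of $\cA$ at $x\cap\operatorname{int}\mathbb{D}$. On filtration quotients, the map $\cA^{\mathbb{D}}(V)\to\cA_c$ is
\[
\Sec_c(\Sym^j\operatorname{int}\mathbb{D};\cE)\longrightarrow\Sec_c(\Sym^jV;\cE).
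\]
The complement of $\Sym^j\operatorname{int}\mathbb{D}$ is fibred by closed rays, so by (3) this is an equivalence.

\emph{Step 3: $\partial_a^WF_{\mathbb{D}}(\mathbb{D})\simeq\cA^{\mathbb{D}}(V)$.} Regard both sides as functors of $O$, and take $k\geqslant2a$. The left side sends cubes of $k+1$ cocores to cartesian cubes, by the convergence theorem and (C3). So does the right side, by the filtration. On unions of a collar and discs the left side is isotopy invariant, and so agrees with its sheafification \cite{W99,BW}. Handle induction finishes this step.

Finally, $\partial_a^WF_{\mathbb{D}}(\mathbb{D})\simeq\Omega^V\partial_a^WF$, compatibly with the scanning map of Step 2. So $\Omega^V$ applied to our map of spectra is an equivalence, and therefore so is the map itself.
\end{proof}

\section{Coloured graphs}\label{sec:graphs}

We now replace the poset $\cP$ by a space of graphs. This introduces graphs with cycles of a single colour. They contribute nothing, but they make the dependence on the colours easy to linearise.

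\begin{definition}
An \textbf{$S$--marked graph} is a finite graph $\Gamma$ with a map from $S$ to its vertices. We require that every component contain a marked vertex and that unmarked vertices have valence at least three. A \textbf{colouring} is a function $\pi_0(\Gamma\smallsetminus S)\to T$.

The space $\cZ(S,T)$ of coloured metric graphs is glued from the cubes $[0,\infty]^{E(\Gamma)}$. An edge of length $0$ is collapsed, and an edge of length $\infty$ is deleted. After this, unmarked components are discarded, unmarked leaves are pruned, and unmarked bivalent vertices are erased.
\end{definition}

The type $\tau(\Gamma)\in\cP$ records which marks coincide and which are joined by a path of colour $c$. Let $\Gamma^\circ$ be the union of the marked vertices and the edges of non-base colour. Put
\[
g(\Gamma)=\dim H_1(\Gamma),\qquad a(\Gamma)=\dim H_1(\Gamma^\circ,S),
\]
where in the relative group $S$ stands for the set of marked vertices. The type, $g$ and $a$ can only decrease when a graph degenerates. The locus $g\leqslant m$ is compact and has finitely many cells. There are natural surjections $H_1(\Gamma)\to N_p$ and $H_1(\Gamma^\circ,S)\to H_p$, where $p=\tau(\Gamma)$. The first is an isomorphism exactly when $\Gamma$ has no cycle of a single colour, and then so is the second.

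We will often use the following remark. Suppose that an automorphism of a connected graph has a fixed point and acts trivially on $H_1$. By the Lefschetz formula, its fixed set is connected and contains every cycle. If the rank is at least two, the same formula shows that a fixed point always exists. It follows that automorphisms of a marked graph act freely on bases of $H_1$, as do those of a graph as in the introduction.

Fix $\nu$ and order the set $R=S/\nu\times T$. A half-edge at $(s,c)\in R$ means a half-edge of colour $c$ at $s$. Call a graph \textbf{simple} if it has no unmarked vertices and no loops, and each $(s,c)$ is joined by at most one edge to later elements of $R$. A simple graph has no cycle of a single colour.

\begin{lemma}\label{lem:stem}
The graphs that have given type, given $g$ and given $a$, and are not simple, form a space with $H_c^*=0$. This remains true if the graphs are equipped with bases of $H_1(\Gamma)$, of $H_1(\Gamma^\circ,S)$, or of both.
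\end{lemma}
\begin{proof}
Go through $R=\{r_1,r_2,\dots\}$ in order, ignoring at each stage the edges attached to earlier elements. Let $\cZ_i$ be the closed locus where each of $r_1,\dots,r_i$ has either no remaining half-edge, or exactly one, which leads to a marked vertex. The last of these loci consists of the simple graphs.

In $\cZ_{i-1}\smallsetminus\cZ_i$, the element $r_i$ has at least two remaining half-edges, or has exactly one, which leads to an unmarked vertex. Let $O$ be the locus of the first kind. Move the remaining half-edges to a new unmarked vertex, and join this to the old vertex by an edge of the same colour and of length $\ell\geqslant0$. This defines a homeomorphism
\[
O\times[0,\infty)\cong\cZ_{i-1}\smallsetminus\cZ_i,
\]
whose inverse collapses the new edge. It preserves both homology groups, so it extends to bases. Since $H_c^*([0,\infty))=0$, the lemma follows.
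\end{proof}

Let $\bZ_{g,\leqslant a}(S,T)$ be the one-point compactification of the space of graphs with $g(\Gamma)=g$ and $a(\Gamma)\leqslant a$, equipped with an orthonormal basis of $H_1(\Gamma)$. Define $\bZ_{g,a}(S,T)$ similarly, but require $a(\Gamma)=a$ and include a basis of $H_1(\Gamma^\circ,S)$ as well. These are finite complexes. They are contravariant in $S$ and covariant in $T$. We extend them to simplicial sets $K$ by realisation, so that colours become points of $|K|$. For $g\geqslant1$ and $T=\ast$, they are stably trivial by lemma \ref{lem:stem}.

\begin{proposition}\label{prop:graphs}
For $g\geqslant1$ there are equivariant equivalences, natural in $S$ and $K$,
\[
\partial_g\bigl(L_{S,a}(K)|_{W=0}\bigr)\simeq S^{\ad_g}\wedge D\bZ_{g,\leqslant a}(S,K),
\]
\[
\partial_g\partial_a^WL_{S,a}(K)\simeq S^{\ad_g+\ad_a}\wedge D\bZ_{g,a}(S,K).
\]
The first is compatible with varying $a$.
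\end{proposition}
\begin{proof}
By lemma \ref{lem:colin}(i) we may take $K$ to be a finite set $T$. We claim that lemma \ref{lem:down} applies to the locus $g\leqslant m$ in $\cZ(S,T)$, for all large $m$. By lemma \ref{lem:stem}, we need only consider the simple graphs in $\cZ(p)$. These form a product, over $r\in R$, of wedges of $m_r$ copies of $[0,\infty)$. The coordinate is the reciprocal of length, and $m_r$ is the number of later elements in the block of $r$. If all $\lambda_c=\nu$ then the product is a point. Otherwise some $m_r$ equals $1$, and $H_c^*$ vanishes. This proves the claim.

By proposition \ref{prop:linear} and \eqref{eq:sphere}, the first derivative in the statement is $\lim_\cP\mathcal{F}$. Here $\mathcal{F}_p=S^{\ad_g}\wedge D\Fr(N_p)_+$ if $\dim N_p=g$ and $\dim H_p\leqslant a$, and $\mathcal{F}_p$ is trivial otherwise. By the claim, this limit is $\Sec(\cZ;\tau^*\mathcal{F})$.

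Restrict to the closed locus where $g(\Gamma)\leqslant g$ and $a(\Gamma)\leqslant a$. There $\tau^*\mathcal{F}$ is supported on the open set of graphs with $g(\Gamma)=g$ that have no cycle of a single colour. On this set $N_p=H_1(\Gamma)$. Now extend by zero to all the graphs in the locus with $g(\Gamma)=g$. The result is a natural map to $S^{\ad_g}\wedge D\bZ_{g,\leqslant a}(S,T)$. The strata removed in the first step, and those added in the second, consist of graphs with a cycle of a single colour. So both steps are equivalences by lemma \ref{lem:stem}.

The second equivalence is proved in the same way, using frames of both $N_p$ and $H_p$.
\end{proof}

\section{Linearising the spaces of graphs}\label{sec:compute}

It remains to linearise in $K$ and to take the colimit over $S$. We do this first for fixed $a$, where graphs with hairs appear. We then do it for all $a$ together, where the hairs disappear.

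A \textbf{hairy graph} is a connected metric graph $C$ with a non-empty set $\partial C$ of leaves and with no bivalent vertices. Let $\bC_{g,a}$ be the one-point compactification of the space of hairy graphs with $\dim H_1(C)=g$ and $\dim H_1(C,\partial C)=a$, equipped with orthonormal bases of both groups. In this space a forest may collapse if it contains no leaf. Counting half-edges shows that $C$ has at most $3a$ edges. Automorphisms act freely on bases of $H_1(C,\partial C)$, so $\bC_{g,a}$ is a finite free $O(g)$--complex.

The \textbf{core} of a connected graph is the smallest connected subgraph that contains all its cycles.

\begin{lemma}\label{lem:free}
For $n\geqslant2$, $\Sigma^\infty\bC_{n,a}$ is a finite free $O(a)$--spectrum.
\end{lemma}
\begin{proof}
A hairy graph consists of its core and of rooted trees attached at distinct points. The trees with $h\geqslant2$ leaves form the product of $[0,\infty)$ with the space of those whose root has valence at least two. The first coordinate is the length of the root edge, as in lemma \ref{lem:stem}. Stratify by the core, the attaching points and the numbers of leaves. We see that the closed locus where some tree has more than one leaf has $H_c^*=0$.

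On the complement, an automorphism that acts trivially on $H_1(C)$ is trivial on the core, and hence is trivial. So $O(a)$ acts freely there.
\end{proof}

\begin{proposition}\label{prop:hairy}
For $g\geqslant1$ there is an $O(g)\times O(a)$--equivariant equivalence
\[
\Lin\colim_S\bZ_{g,a}(S,-)\simeq\Sigma^\infty\bC_{g,a}.
\]
\end{proposition}
\begin{proof}
For $K=S^k$, the closed locus where at least two components of $\Gamma\smallsetminus S$ have non-base colours is built from cells of dimension at least $2k$. So it has trivial linearisation. The quotient by it is $\mathbf{Y}_S\wedge K$, where $\mathbf{Y}_S$ parametrises marked graphs with one distinguished component of $\Gamma\smallsetminus S$. The metric completion of that component is a hairy graph $C$. Define $\mathbf{Y}_S\to\bC_{g,a}$ by retaining $C$ if $\dim H_1(C)=g$, and by sending all other graphs to the basepoint.

Filter both sides by the number of edges of $C$. Since $\Aut C$ acts freely on bases, it suffices to fix $C$ and its lengths. Let $\mathbf{B}_S$ be the compactified space of the remaining data. These are an $S$--marked graph $\Gamma_0$, a map from $\partial C$ to its marked vertices such that $\Gamma_0\cup C$ has rank $g$, and a basis of $H_1(\Gamma_0\cup C)$. We must show that $\colim_S\mathbf{B}_S$ is trivial if $\dim H_1(C)<g$, and is $\Fr(H_1C)_+$ if $\dim H_1(C)=g$.

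For $\phi\colon\partial C\to S$, let $\mathbf{B}_{S,\phi}$ be the analogous space in which the leaves are attached by $\phi$. Then
\[
\colim_{(S,\phi)}\mathbf{B}_{S,\phi}\simeq\colim_S\mathbf{B}_S.
\]
To see this, filter by the number $r$ of marked vertices. The category of pairs $(S,\phi)$ with a surjection $S\to\{1,\dots,r\}$ has one component for each map $\partial C\to\{1,\dots,r\}$, and each component has a terminal object. So the filtration quotients agree.

We now use the following homotopy, which we call \emph{growing legs}. Move each mark to the tip of a new edge of length $t$, for $0\leqslant t\leqslant\infty$. When $t=\infty$, the graph $\Gamma_0$ has become the discrete set $S$. If $\phi$ is injective and the leaves of $C$ follow their marks, then the homology of $\Gamma_0\cup C$ is unchanged for $t<\infty$.

Suppose that $\dim H_1(C)<g$. Growing legs contracts $\mathbf{B}_{S,\phi}$ to the basepoint whenever $\phi$ is injective. The natural surjection $\partial C\sqcup S\to S$ factors the identity of the colimit through such terms. So the colimit is trivial.

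Suppose that $\dim H_1(C)=g$. Then $\mathbf{B}_{S,\phi}$ is a point unless $\phi$ is injective. If $\phi$ is injective, growing legs deforms it to $\Fr(H_1C)_+$. The category of injective $\phi$ is connected, and union under $\partial C$ makes its classifying space an $H$--space. The fold map shows that squaring is homotopic to the identity. Hence the classifying space is contractible.
\end{proof}

\begin{proposition}\label{prop:closed}
For $n\geqslant2$ there is an $O(n)$--equivariant equivalence
\[
\colim_a\Lin\colim_S\bZ_{n,\leqslant a}(S,-)\simeq\Sigma^\infty\Sigma\cX_n^+.
\]
\end{proposition}
\begin{proof}
Consider the uncoloured marked graphs of rank $n$ for which some component $C$ of $\Gamma\smallsetminus S$ has rank $n$. They form an open subset of the graphs of rank $n$. Let $\bW_S$ be its one-point compactification, with a basis of $H_1$ included. Recording the colour of $C$ defines natural maps
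\[
\bZ_{n,\leqslant a}(S,K)\longrightarrow\bW_S\wedge K.
\]
Filter the target by $\dim H_1(C,\partial C)$. These maps respect the filtrations.

Apply $\Lin$ and pass to the $a^{th}$ filtration quotient. We obtain the $O(a)$--orbits of the map that collapses the part of $\mathbf{Y}_S$ where $\dim H_1(C)<n$. The previous proof shows that this part has trivial colimit over $S$. So the left hand side of the proposition is $\Sigma^\infty\colim_S\bW_S$.

Let $\mathcal{K}_S$ be the space of graphs obtained from a point $\Gamma$ of $\cX_n$ by attaching trees, adding tree components and choosing marks. All leaves and all isolated vertices must be marked, but we now allow the component of $\Gamma$ to have no marks. The edges of the trees may have lengths in $[0,\infty]$, and so $\mathcal{K}_S\to\cX_n$ is proper. Let $\mathcal{H}_S$ be the closed subspace where some mark lies on $\Gamma$. Let $\mathcal{N}_S$ be the closed subspace where the component of $\Gamma$ has no marks. These are disjoint, and $\bW_S$ is the compactification of the complement of their union. So there is a cofibre sequence
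\[
\mathcal{N}_S^+\longrightarrow(\mathcal{K}_S\smallsetminus\mathcal{H}_S)^+\longrightarrow\bW_S.
\]
Growing legs shows that the projection $\mathcal{N}_S^+\to\cX_n^+$ is an equivalence. The category of sets $S$ has a terminal object, so $\colim_S\mathcal{N}_S^+\simeq\cX_n^+$. It remains to show that the middle term has acyclic colimit.

Filtering by the cells of $\cX_n$, we may fix $\Gamma$. Send each mark to the pair consisting of its nearest point on $\Gamma$ and its distance from $\Gamma$. This is a natural map from the fibre of $\mathcal{K}_S$ to $(C\Gamma)^S$, where the vertex of the cone $C\Gamma$ lies at distance $\infty$. For $A\subset S$, consider the locus in either space where the marks in $A$ lie on $\Gamma$. It deforms to $\Gamma^A$, by growing legs at the other marks. So the fibre of $\mathcal{K}_S$, modulo that of $\mathcal{H}_S$, is naturally equivalent to $(C\Gamma/\Gamma)^{\wedge S}$.

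Put $Y=\colim_S(C\Gamma/\Gamma)^{\wedge S}$, which is a connected space. Disjoint union gives a map $Y\wedge Y\to Y$. The fold map shows that its composite with the diagonal is homotopic to the identity. But the diagonal $Y\to Y\wedge Y$ is zero on the lowest non-vanishing reduced homology group. So $Y$ is acyclic.
\end{proof}

\section{The derivatives of $B\Top(V)$}\label{sec:main}

We can now assemble the proof. Put $U_a(W)=\partial_nT_a^WF(-,W)$. By scanning, $T_0^WF(V,-)$ has no homotopy above degree $\dim V$. So $U_0$ is trivial by (C2).

\begin{proposition}\label{prop:tower}
Let $n\geqslant2$.
\begin{enumerate}
\item[(i)] The functor $V\mapsto\partial_a^WF(V,-)$ is polynomial. For $g\geqslant1$ its $g^{th}$ derivative is $S^{\ad_g+\ad_a}\wedge D\bC_{g,a}$.
\item[(ii)] The tower $U_a(0)$ is pro-constant. Its limit is the $O(n)$--spectrum $S^{\ad_n}\wedge D(\Sigma\cX_n^+)$.
\item[(iii)] The map $U_a(0)\to U_a(\HH)$ has nilpotent fibre.
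\item[(iv)] The fibre of $\partial_nF(-,\HH)\to U_a(\HH)$ is $a$--connected.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By proposition \ref{prop:fixedV}, the functor is $\lim_S\Colin\partial_a^WL_{S,a}$. Each $\partial^W_aL_{S,a}(K)$ is polynomial of degree at most $a$ in $V$, by \eqref{eq:sphere}. Take the tower of each term and pass to the limit. This gives a finite filtration whose bottom term is constant. By propositions \ref{prop:graphs} and \ref{prop:hairy}, its $g^{th}$ quotient is
\[
\bigl(S^{\ad_a}\wedge D\bC_{g,a}\wedge S^{gV}\bigr)^{hO(g)}.
\]
As $\bC_{g,a}$ is finite free over $O(g)$, this functor is homogeneous with the stated derivative. We have also shown that $\partial_n$ commutes with the limit.

(ii) The $a^{th}$ layer of $U_a(W)$ is $(\Lambda_a\wedge S^{aW})_{hO(a)}$, where $\Lambda_a=\partial_n\partial_a^WF$. By (i) and lemma \ref{lem:free}, $\Lambda_a$ is a finite free $O(a)$--spectrum. The map \eqref{eq:germs} induces
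\[
U_a(W)\longrightarrow\lim_S\Colin\partial_nL_{S,a}.
\]
We claim that this is an equivalence. By (i), $\Lambda_a$ is the limit of the spectra $\Sigma^k\partial_n\partial_a^WL_{S,a}(S^k)$. These are also finite free over $O(a)$, by proposition \ref{prop:linear} and lemma \ref{lem:colin}(i). So on every layer we may replace homotopy orbits by homotopy fixed points, which commute with the limit. The claim follows by induction on $a$.

Now set $W=0$. By proposition \ref{prop:graphs}, $U_a(0)\simeq S^{\ad_n}\wedge DP_a$, where $P_a=\Lin\colim_S\bZ_{n,\leqslant a}(S,-)$. The cofibre of $P_{a-1}\to P_a$ is $\Sigma^\infty(\bC_{n,a})_{hO(a)}$, which is finite by lemma \ref{lem:free}. So each $P_a$ is finite. By proposition \ref{prop:closed}, $\colim_aP_a$ is the finite spectrum $\Sigma^\infty\Sigma\cX_n^+$. A sequence of finite spectra with finite colimit is ind-constant, and (ii) follows.

(iii) Since $\Lambda_b$ is finite free, the $b^{th}$ layer lies in the thick subcategory generated by $S^{bW}$. On that functor, $0\to\HH$ induces $e^b$.

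(iv) Consider the $b^{th}$ layer of the $W$--tower of $F$, evaluated at $W=\HH$. By (i) it is $\Omega^\infty$ of a polynomial functor of $V$. The $g^{th}$ layer of that functor, for $g\geqslant1$, is built from finitely many terms
\[
\bigl(S^{-E(C)}\wedge S^{\Hom(H_1C,\,V)}\wedge S^{\Hom(H_1(C,\partial C),\,\HH)}\bigr)_{h\Aut C}.
\]
Here $C$ has at most $3b$ edges and $\dim H_1(C,\partial C)=b$. So the $g^{th}$ derivative has no homotopy below degree $4b-3b=b$. By (C5), applying $(-)^{(n)}$ to the $b^{th}$ layer gives a space with no homotopy below degree $n\dim V+b$.

By scanning and lemma \ref{lem:converge}, $F(V,\HH)$ agrees with the limit of its $W$--tower above degree $\dim V$. The construction $(-)^{(n)}$ commutes with this limit. So (iv) follows from (C2).
\end{proof}

\begin{theorem}\label{thm:main}
For every $n\geqslant2$ there is an equivalence of spectra with $O(n)$--action
\[
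\partial_nB\Top\simeq S^{1+\ad_n}\wedge D(\cX_n^+).
\]
\end{theorem}
\begin{proof}
Let $\Phi$ be the fibre of the $O(n)$--equivariant map $\partial_nF(-,0)\to\lim_aU_a(0)$. By \eqref{eq:morlet} and proposition \ref{prop:tower}(ii), it suffices to show that $\Phi$ is trivial. For this we may forget the action of $O(n)$. Consider the square of towers of $G$--spectra
\[
\begin{array}{ccc}
\partial_nF(-,0)&\longrightarrow&U_a(0)\\
\downarrow&&\downarrow\\
\partial_nF(-,\HH)&\longrightarrow&U_a(\HH).
\end{array}
\]
The group acts trivially on the top row. The fibres of the top row form a tower pro-isomorphic to $\Phi$, by proposition \ref{prop:tower}(ii). The vertical maps have nilpotent fibres, by propositions \ref{prop:tate} and \ref{prop:tower}(iii). The fibre of the bottom row is $a$--connected, by proposition \ref{prop:tower}(iv). So $\Phi\simeq\ast$ by lemma \ref{lem:detect}.
\end{proof}

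\section{Graph homology}\label{sec:apps}

As an application, we make the layers of the tower explicit. Write $S^{-E(\Gamma)}$ for the dual of the sphere of the permutation representation of $\Aut\Gamma$ on the edges of $\Gamma$.

\begin{corollary}
For $n\geqslant2$, the spectrum $\partial_nB\Top$ has a finite filtration whose quotients are
\[
O(n)_+\wedge_{\Aut\Gamma}S^{1-E(\Gamma)},
\]
one for each isomorphism class of connected graphs $\Gamma$ of rank $n$ with all valences at least three. The $n^{th}$ layer of the tower at $\R^d$ has no homotopy below degree $n(d-3)+4$. For $i\geqslant1$, its $i^{th}$ rational homotopy group is
\[
H_c^{nd+1-i}\bigl(\cX_n/O(n);\,(\det H_1)^{\otimes d}\otimes\mathbb{Q}\bigr).
\]
\end{corollary}
\begin{proof}
Filter $\cX_n^+$ by the number of edges, which is at most $3n-3$. The stratum of $\Gamma$ is $\bigl((0,\infty)^{E(\Gamma)}\times O(n)\bigr)/\Aut\Gamma$, and the action is free. Dualising gives the filtration and the connectivity. The stabilisers of the action of $O(n)$ on $\cX_n$ are finite. So rationally the layer is given by the suspension of the compactly supported sections of $S^{H_1\otimes\R^d}$ over $\cX_n/O(n)$.
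\end{proof}

The last group is computed by a complex spanned by graphs, each oriented by $\det\R^{E(\Gamma)}\otimes(\det H_1)^{\otimes d}$, whose differential is dual to collapsing an edge. This is the part of loop order $n$ in Kontsevich's graph complex, with loops and multiple edges allowed. The trivalent graphs lie in the lowest degree, $n(d-3)+4$, as in Watanabe's construction \cite{Wat}.

For example, there are three graphs of rank two. The dumbbell and the figure of eight together form a closed subspace of $\cX_2$ of the form $O\times[0,\infty)$, where the second coordinate is the length of the separating edge. Only the theta graph remains, so
\[
\partial_2B\Top\simeq O(2)_+\wedge_{\Sigma_3\times C_2}S^{1-\R^3}.
\]
Rationally this is $S^{-2}\vee S^{-1}$, in agreement with \cite{KRW}.

\end{document}
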